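\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage,hyperref}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bF}{\mathbb F}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\et}{\mathrm{\acute et}}
\newcommand{\Lt}{\otimes^{\mathbb L}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Fib}{Fib}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\dlog}{dlog}
\setlist[enumerate]{label={\upshape(\alph*)}}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{pp}[thm]{}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{thm}

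\begin{document}

\title{Torsion in the $K$-theory of complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Geisser--Levine theorem to singular rings: if a Noetherian local
$\bF_p$-algebra $R$ is a complete intersection that is regular in codimension
$n-1$, then $K_n(R)$ has no $p$-torsion. If $R$ is regular in codimension $n$,
then $K_n(R)/p^r$ injects into its counterpart for the fraction field. Both
bounds are optimal for all $n$ and $p$. The main step is purity for syntomic
cohomology in every weight and every characteristic: for a local complete
intersection $(R,\fm)$, the groups $H^i_\fm(R,\bZ/p^r(n))$ vanish for
$i<\dim(R)$. This also extends the comparison of syntomic complexes with
$p$-adic vanishing cycles to singular schemes, and rules out $p$-torsion in
local Chow groups of codimension two.
\end{abstract}

\maketitle
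\tableofcontents

\section{The Geisser--Levine theorem for singular rings}

\subsection{Torsion theorems}

A field of characteristic $p$ has no nontrivial $p$-th roots of unity, that is,
no $p$-torsion in $K_1$. Geisser and Levine \cite{GL00} proved the same for all
the $K$-groups of every regular local $\bF_p$-algebra. Singularities, on the
other hand, produce a great deal of $p$-torsion, as in the calculations of
\cite{HM97} and \cite{Hes07}. This raises the problem of determining how much of
the theorem survives for singular rings. We solve it for complete intersections
by giving the optimal range in terms of the codimension of the singular locus.

\begin{thm}[Theorem \ref{K-pf}]\label{K}
Let $R$ be a Noetherian local $\bF_p$-algebra that is a complete intersection,
let $F$ be its total ring of fractions, and let $n,r\ge1$.
\begin{enumerate}
\item If $R$ is regular in codimension $n-1$, then $K_n(R)$ has no $p$-torsion.
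\item If $R$ is regular in codimension $n$, then
$K_n(R)/p^r\to K_n(F)/p^r$ is injective.
\item If $R$ is regular in codimension $n+1$, then
\[
\textstyle K_n(R)/p^r=\bigcap_{\mathrm{ht}(\fp)=1}K_n(R_\fp)/p^r
\quad\text{inside}\quad K_n(F)/p^r.
\]
\end{enumerate}
If the residue field is infinite, then in {\upshape(a)} the Milnor $K$-group
$K_n^M(R)$ has no $p$-torsion either, and in {\upshape(b)} we have
$K_n^M(R)/p^r\cong K_n(R)/p^r$.
\end{thm}

For instance, if $R$ has an isolated singularity of dimension $d$, then
$K_n(R)$ has no $p$-torsion for $n\le d$, however bad the singularity is. The
codimension bounds in (a) and (b) cannot be lowered for any $n$ or $p$
(Example \ref{sharp}), and (b) is false for Cohen--Macaulay rings
(Example \ref{CM}). The closest earlier results are the following.
\begin{itemize}
\item For fields, (a) with $n=2$ was conjectured by Tate and proved by Suslin
\cite{Sus87}. Milnor $K$-theory was treated by Bloch--Kato--Gabber \cite{BK86}
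and Izhboldin \cite{Izh91}. The case of regular $R$ is due to Geisser--Levine
\cite{GL00} and, for Milnor $K$-theory, to Kerz \cite{Ker09}.
\item Kelly--Morrow \cite{KM21} extended the Geisser--Levine theorem to Cartier
smooth local rings, such as valuation rings. The Noetherian rings in this class
are regular. Morrow \cite{Mor19} proved a version for the pro-system of
thickenings of a closed subscheme of a regular scheme.
\item For $n=1$, parts (a) and (b) are elementary properties of reduced and of
normal rings. Part (c) then says that the divisor class group has no
$p$-torsion, which follows from a theorem of Gabber \cite[Theorem~5]{Gab04}.
\end{itemize}

Gabber's theorem has the following counterpart for cycles of codimension two.

\begin{thm}[Theorem \ref{CH-pf}]\label{CH}
For an excellent, strictly Henselian, local $\bF_p$-algebra $R$ that is a
complete intersection and is regular in codimension $4$, the group
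$\CH^2(\Spec R)$ has no $p$-torsion.
\end{thm}

\subsection{Purity in arbitrary weight}

We deduce these results from a statement that holds in every characteristic.
It concerns the syntomic complexes $\bZ/p^r(n)$ of \cite{BMS19} and
\cite{BL22}, which extend the \'etale sheaves $\mu_{p^r}^{\otimes n}$ to schemes
on which $p$ is not invertible.

\begin{thm}[Theorem \ref{purity-pf}]\label{purity}
For a Noetherian local ring $(R,\fm)$ that is a complete intersection, a prime
$p$, and integers $n\ge0$ and $r\ge1$,
\[
H^i_\fm(R,\bZ/p^r(n))=0\quad\text{for}\quad i<\dim(R).
\]
\end{thm}

When $p$ is invertible in $R$, this is due to Gabber \cite[Theorem~3]{Gab04}.
In weights $0$ and $1$ the coefficients are the group schemes $\bZ/p^r$ and
$\mu_{p^r}$, and the result is due to \v{C}esnavi\v{c}ius--Scholze
\cite[Theorem~1.1.1]{CS24}. Their theorem was reproved by Madapusi--Mondal
\cite{MM25} by means of $F$-gauges. To our knowledge, for singular $R$ of residue
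characteristic $p$, both Theorem \ref{K} and Theorem \ref{purity} were open for
every $n\ge2$, although we do not know of a place where they were recorded as
conjectures.

In mixed characteristic we do not treat Quillen's $K$-groups, but we obtain the
following analogue of Theorem \ref{K}. For regular $X$, its first assertion is a
theorem of Bhatt--Mathew \cite[Theorem~1.8]{BM23}, which we use in the proof.

\begin{thm}[Theorem \ref{mixed-pf}]\label{mixed}
Let $X$ be a Noetherian, finite-dimensional, $\bZ$-flat scheme. Suppose that its
local rings of residue characteristic $p$ are complete intersections, and that
those among them of dimension $\le n$ are regular. Then
\[
H^i(X,\bZ/p^r(n))\to H^i_\et(X[\tfrac1p],\mu_{p^r}^{\otimes n})
\quad\text{is}\quad
\begin{cases}\text{bijective for } i<n,\\ \text{injective for } i=n.\end{cases}
\]
If, in addition, $X=\Spec(R)$ with $R$ Henselian local with an infinite residue
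field of characteristic $p$, then the Galois symbol
$K_n^M(R)/p^r\to H^n_\et(R[\frac1p],\mu_{p^r}^{\otimes n})$ is injective.
\end{thm}

\subsection{An overview of the proofs}

Let $R$ be a local complete intersection of dimension $d$ and residue
characteristic $p$. The argument has four steps.
\begin{enumerate}[label={\upshape(\arabic*)}]
\item The complexes $(\bigwedge^jL_{R/\bZ})[-j]$ have no local cohomology below
degree $d$, for any $j$. Their derived reductions modulo $p$ have none below
degree $d-1$ (\S\ref{s:depth}). This is a derived form of the classical depth
estimates for differential forms, as in \cite{Gre75}.
\item After we adjoin the $p$-power roots of unity, the cones of the Bott maps
$\bZ/p(w-1)\to\bZ/p(w)$ are built from these reductions. Cohomology with
supports in $\{p=0\}$ is built from the \emph{fibers} of the Bott maps, which
restores the lost degree and gives Theorem \ref{purity} (\S\ref{s:purity}). The
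technique of gaining this degree from the additional parameter of
$\mathbb A_{\mathrm{inf}}$ is due to \cite{CS24}.
\item Purity implies that the singular locus does not affect cohomology in low
degrees. Thus, in these degrees, results for regular schemes carry over
(\S\ref{s:global}).
\item A simplicial resolution by ind-smooth algebras expresses $K$-theory in
terms of syntomic cohomology, and Theorem \ref{K} follows (\S\ref{s:K}).
\end{enumerate}

\subsection{Notation and conventions}

Rings are commutative and $p$ is a fixed prime. A Noetherian local ring is a
\emph{complete intersection} if its completion is cut out in a regular local
ring by a regular sequence. This property passes to localizations at primes. A
Noetherian ring is \emph{regular in codimension $c$} if its local rings of
dimension $\le c$ are regular.

Complexes are objects of the derived $\infty$-category $\cD(\bZ)$ and are
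indexed cohomologically. Their exterior powers and their reductions modulo $p^r$
are derived. A hat denotes $p$-adic completion. We write $K(-)$ for connective
$K$-theory, so that there are exact sequences
\[
0\to K_n(R)/p\to K_n(R;\bZ/p)\to K_{n-1}(R)[p]\to0 .
\]
An $\bF_p$-algebra is \emph{ind-smooth} if it is a filtered colimit of smooth
$\bF_p$-algebras. By Popescu's theorem, regular $\bF_p$-algebras are ind-smooth.

\section{Purity for syntomic cohomology}

In this section we prove Theorem \ref{purity}. We state the facts that we need
about syntomic complexes in \S\ref{s:inputs}, record a depth estimate in
\S\ref{s:depth}, and combine the two in \S\ref{s:purity}.

\subsection{Inputs from prismatic cohomology}\label{s:inputs}

\begin{pp}[Syntomic complexes]\label{syn}
For a ring $B$, we let $\bZ/p^r(n)(B)$ be the reduction modulo $p^r$ of the
complex $R\Gamma_{\mathrm{syn}}(\Spec B,\bZ_p(n))$ of \cite[\S8.4]{BL22}, and we
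write $H^i(B,\bZ/p^r(n))$ for its cohomology. We use the following properties
from \cite[\S7.4 and \S8.4]{BL22}.
\begin{enumerate}
\item The functor $\bZ/p^r(n)$ satisfies fpqc descent and commutes with filtered
colimits. In particular, it extends to schemes and has a cohomology with
supports.
\item On $\bZ[\frac1p]$-algebras it is $R\Gamma_\et(-,\mu_{p^r}^{\otimes n})$. If
$B$ has bounded $p$-power torsion, then the fiber of
$\bZ/p^r(n)(B)\to\bZ/p^r(n)(B[\frac1p])$ does not change when $B$ is replaced by
$\widehat B$.
\item If $S$ is $p$-complete with bounded $p$-power torsion, then, compatibly
with products,
\[
\bZ/p^r(n)(S)\cong\Fib\big(\varphi-\mathrm{can}\colon
\cN^{n}\Delta_S\{n\}\to\Delta_S\{n\}\big)/p^r .
\]
Here $\Delta_S\{n\}$ is the Breuil--Kisin twisted absolute prismatic cohomology
of $S$, and $\cN^\bullet$ is its decreasing Nygaard filtration.
\end{enumerate}
\end{pp}

\begin{pp}[The cyclotomic base]\label{cyc}
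Set $D:=\bZ[\mu_{p^\infty}]$ and $\cO:=\widehat D$. The ring $\cO$ is
perfectoid, and we let $(A,I)$ be the perfect prism with $A/I=\cO$. The ring
$A/p$ is a perfect valuation ring of rank $1$, and $A\{1\}$ is a free $A$-module
of rank $1$. A compatible system of primitive $p$-power roots of unity gives a
generator
\[
\varepsilon\in T_p(\cO^\times)\cong(\cN^1A\{1\})^{\varphi=1}.
\]
The image of $\varepsilon$ in $A\{1\}/p$ is nonzero. Indeed, both $A$ and
$A/\cN^1A\cong\cO$ are $p$-torsion free, so otherwise $\varepsilon$ would be
divisible by $p$ in $T_p(\cO^\times)$.

The following hold functorially for $p$-complete $\cO$-algebras $S$ with bounded
$p$-power torsion.
\begin{enumerate}
\item The complex $\Delta_S$ agrees with the prismatic cohomology of $S$
relative to $A$, and $\Delta_S\{n\}\cong\Delta_S\otimes_AA\{n\}$
\cite[\S4.4]{BL22}. The complex $\overline\Delta_S:=\Delta_S\Lt_A\cO$ is the
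$p$-completed colimit of an increasing filtration $\Fil_j$, indexed by $j\ge0$,
whose graded pieces are the $p$-completions of $(\bigwedge^jL_{S/\cO})[-j]$
\cite[Construction~7.6]{BS22}.
\item For $j\ge0$, we have
$\cN^j\Delta_S/\cN^{j+1}\Delta_S\cong\Fil_j\overline\Delta_S$ in $\cD(\bZ)$
\cite[\S5.1 and \S5.6]{BL22}.
\item The \'etale comparison maps induce an isomorphism
\cite[Theorem~8.5.1]{BL22}
\[
\varinjlim\big(\bZ/p(n)(S)\xrightarrow{\varepsilon}\bZ/p(n+1)(S)
\xrightarrow{\varepsilon}\cdots\big)
\cong R\Gamma_\et(S[\tfrac1p],\mu_p^{\otimes n}).
\]
\end{enumerate}
In (a) and (b), we have trivialized the twists on the graded pieces by fixing a
generator of $I$.
\end{pp}

\begin{pp}[Characteristic $p$]\label{charp}
For an $\bF_p$-algebra $B$, let $\nu^w(B)$ and $\widetilde\nu^w(B)$ be the kernel
and the cokernel of
\begin{equation}\label{cartier}
C^{-1}-1\colon\Omega^w_B\to\Omega^w_B/d\Omega^{w-1}_B,
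\end{equation}
where
$C^{-1}(b\,dy_1\wedge\dots\wedge dy_w)
=b^p(y_1\cdots y_w)^{p-1}dy_1\wedge\dots\wedge dy_w$.
For ind-smooth $B$, the complex $\bZ/p(w)(B)$ is functorially identified with
\eqref{cartier}, placed in degrees $w$ and $w+1$ (see \cite[\S8]{BMS19} and
\cite[\S4]{CMM21}). On simplicial $\bF_p$-algebras, the functor $\bZ/p(w)$
commutes with sifted colimits \cite[Theorem~5.1]{AMMN22}, so its value on any
$\bF_p$-algebra may be computed from a simplicial resolution.
\end{pp}

\subsection{The depth of exterior powers of the cotangent complex}\label{s:depth}

Until the end of \S\ref{s:purity}, we fix a Noetherian local complete
intersection $(R,\fm)$ of dimension $d$ and a system of parameters
$x_1,\dots,x_d\in\fm$.

\begin{pp}[Good algebras and deep functors]\label{deep}
We call an $R$-algebra $B$ \emph{good} if it is flat and $L_{B/\bZ}$ has
Tor-amplitude in $[-1,0]$. The ring $R$ itself is good by
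\cite[Theorem~1.2]{Avr99}, and localizations of good algebras are good. Since
$D$ is a filtered union of $\bZ$-flat hypersurfaces, $B\otimes_\bZ D$ is good
whenever $B$ is.

For a functor $\Phi$ from good $R$-algebras to $\cD(\bZ)$, we let $\Phi_\fm(B)$
be the total fiber of the cube
\[
\textstyle J\mapsto\Phi\big(B[1/\prod_{i\in J}x_i]\big),
\qquad J\subset\{1,\dots,d\}.
\]
If $\Phi$ is a Zariski sheaf, then this is its cohomology with supports in
$V(\fm B)$. The construction $\Phi\mapsto\Phi_\fm$ is a finite limit, so it
commutes with limits and colimits of functors.

We call $\Phi$ \emph{deep} if $\Phi_\fm(B)\in\cD^{\ge d-1}(\bZ)$ for every good
$B$. Deep functors are stable under extensions, fibers, and filtered colimits.
\end{pp}

\begin{lem}\label{depth}
For every $j\ge0$ and every abelian group $G$, the functor
\[
\textstyle\Phi\colon B\mapsto(\bigwedge^jL_{B/\bZ})[-j]\Lt_\bZ G
\quad\text{is deep.}
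\]
\end{lem}

\begin{proof}
We represent $L_{B/\bZ}$ by a complex $M_1\to M_0$ of flat $B$-modules. Then
$\bigwedge^jL_{B/\bZ}$ has a finite filtration with graded pieces
$(\bigwedge^{j-a}M_0\otimes_B\Gamma^aM_1)[a]$ for $0\le a\le j$. Thus
$(\bigwedge^jL_{B/\bZ})[-j]$ has Tor-amplitude in $[0,j]$ over $B$, and hence
over $R$. Its formation commutes with localization and $R$ is Cohen--Macaulay,
so
\[
\textstyle\Phi_\fm(B)\cong
\big(H^d_\fm(R)[-d]\Lt_R(\bigwedge^jL_{B/\bZ})[-j]\big)\Lt_\bZ G .
\]
The complex in parentheses lies in $\cD^{\ge d}(\bZ)$, and $G$ has Tor-dimension
$\le1$ over $\bZ$.
\end{proof}

\subsection{The local purity theorem}\label{s:purity}

For a good $B$, the ring $B\otimes_\bZ D$ is flat over the Noetherian ring $R$,
so its $p$-power torsion is bounded. We let $S_B$ be its $p$-adic completion, an
$\cO$-algebra to which \S\ref{cyc} applies. The cone of a map of deep functors
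need not be deep, so the following statement is a special feature of the Bott
map.

\begin{prop}\label{bott}
For every $w\ge1$, the functor
\[
B\mapsto\Cone\big(\varepsilon\colon\bZ/p(w-1)(S_B)\to\bZ/p(w)(S_B)\big)
\quad\text{is deep.}
\]
\end{prop}

\begin{proof}
We write $S=S_B$ and regard all the complexes below as functors of $B$. Let $G$
be an $\cO/p$-module. Tensoring with $G$ is insensitive to $p$-completion, so
base change for the cotangent complex gives
\[
\textstyle(\Fil_j\overline\Delta_S/\Fil_{j-1}\overline\Delta_S)\Lt_\cO G
\cong(\bigwedge^jL_{B/\bZ})[-j]\Lt_\bZ G .
\]
By Lemma \ref{depth}, each $\Fil_j\overline\Delta_S\Lt_\cO G$ is therefore deep,
and so is their colimit $\overline\Delta_S\Lt_\cO G$. By taking $G=\cO/p$ and
using \S\ref{cyc}(b), we see that
\[
Q_v:=\big(\Delta_S\{v\}/\cN^v\Delta_S\{v\}\big)/p
\quad\text{is deep for every } v\ge0 .
\]

Next we consider
\begin{align*}
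Y&:=\Cone\big(\varepsilon\colon\Delta_S\{w-1\}/p\to\Delta_S\{w\}/p\big),\\
Y'&:=\Cone\big(\varepsilon\colon\cN^{w-1}\Delta_S\{w-1\}/p
\to\cN^w\Delta_S\{w\}/p\big).
\end{align*}
In a basis of $A\{1\}$, the reduction of $\varepsilon$ modulo $p$ is a nonzero
element $b$ of $V:=A/p$, so $Y\cong\Delta_S\Lt_AV/b$. Since $V$ is a perfect
valuation ring of rank $1$, for large $m$ the element $c:=b^{1/p^m}$ satisfies
$IV\subset cV$. Then $V/c$ is an $\cO/p$-module, and $V/b$ is a finite successive
extension of copies of $V/c$. Hence $Y$ is a finite successive extension of
copies of $\overline\Delta_S\Lt_\cO V/c$, so $Y$ is deep.

The maps $\mathrm{can}$ give a fiber sequence
\[
\Fib(\varepsilon\colon Q_{w-1}\to Q_w)\to Y'\to Y
\]
whose outer terms are deep, so $Y'$ is deep. Finally, by \S\ref{syn}(c), the
functor in the statement is the fiber of
$\varphi-\mathrm{can}\colon Y'\to Y$.
\end{proof}

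\begin{thm}\label{purity-pf}
For all $n\ge0$ and $r\ge1$, we have $H^i_\fm(R,\bZ/p^r(n))=0$ for $i<d$.
\end{thm}

\begin{proof}
If $p\notin\fm$, then the coefficients form a finite \'etale group of invertible
order, and the claim is \cite[Theorem~3]{Gab04} (see also
\cite[Theorem~1.1.1]{CS24}). We therefore assume that $p\in\fm$ and, by
d\'evissage, that $r=1$. For a good $B$, we set
\[
\Phi(B):=\Fib\big(\bZ/p(n)(B\otimes_\bZ D)\to
\bZ/p(n)(B\otimes_\bZ D[\tfrac1p])\big).
\]
By \S\ref{syn}(b) and \S\ref{cyc}(c),
\[
\textstyle\Phi(B)[1]\cong\varinjlim_j
\Cone\big(\varepsilon^j\colon\bZ/p(n)(S_B)\to\bZ/p(n+j)(S_B)\big).
\]
Each term of this colimit is a finite successive extension of the cones of
Proposition \ref{bott}. Thus $\Phi[1]$ is deep, that is,
$\Phi_\fm(B)\in\cD^{\ge d}(\bZ)$. Since $V(\fm)$ does not meet
$\Spec(R[\frac1p])$, this means that
\[
R\Gamma_\fm(B\otimes_\bZ D,\bZ/p(n))\in\cD^{\ge d}(\bZ)
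\quad\text{for every good } B .
\]
Every term of the \v{C}ech nerve of the faithfully flat map
$R\to R\otimes_\bZ D$ has the form $B\otimes_\bZ D$ with $B$ good. By fpqc
descent, $R\Gamma_\fm(R,\bZ/p(n))$ is then a limit of objects of
$\cD^{\ge d}(\bZ)$, so it lies in $\cD^{\ge d}(\bZ)$.
\end{proof}

\section{Complete intersections that are regular in low codimension}\label{s:global}

We now pass from local rings to schemes. At the singular points we use
Theorem \ref{purity-pf}, and at the regular points we use bounds that depend on
the weight.

\subsection{Global purity and vanishing cycles}

\begin{pp}[The coniveau spectral sequence]
Let $X$ be a Noetherian scheme of finite dimension and let $Z\subset X$ be
closed. Since $\bZ/p^r(n)$ is a Zariski sheaf that commutes with filtered
colimits of rings, the filtration by codimension gives a spectral sequence
\begin{equation}\label{coniveau}
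E_1^{ab}=\bigoplus_{x\in Z,\ \dim\cO_{X,x}=a}
H^{a+b}_{\fm_x}(\cO_{X,x},\bZ/p^r(n))
\ \Rightarrow\ H^{a+b}_Z(X,\bZ/p^r(n))
\end{equation}
(see \cite[\S1]{CTHK97}). It converges because the filtration is finite.
\end{pp}

\begin{thm}\label{global}
For $X$ and $Z$ as above, suppose that every $\cO_{X,x}$ with $x\in Z$ is a
complete intersection of dimension $\ge d$. Then
$H^i(X,\bZ/p^r(n))\to H^i(X\setminus Z,\bZ/p^r(n))$ is injective for $i<d$ and
bijective for $i<d-1$.
\end{thm}

\begin{proof}
By Theorem \ref{purity-pf} and \eqref{coniveau}, we have
$H^i_Z(X,\bZ/p^r(n))=0$ for $i<d$.
\end{proof}

\begin{thm}\label{mixed-pf}
Theorem {\upshape\ref{mixed}} holds.
\end{thm}

\begin{proof}
On a regular $\bZ$-flat scheme $Y$ with $j\colon Y[\frac1p]\to Y$, the map
$\bZ/p^r(n)\to Rj_*\mu_{p^r}^{\otimes n}$ is bijective on \'etale cohomology
sheaves in degrees $<n$ and injective in degree $n$ \cite[Theorem~1.8]{BM23}.
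Its fiber is therefore concentrated in degrees $\ge n+1$. Consequently,
\[
H^i_{\fm_x}(\cO_{X,x},\bZ/p^r(n))=0\quad\text{for } i\le n
\]
at every point $x$ of $Z:=V(p)$ at which $X$ is regular. At the other points of
$Z$ the local ring has dimension $\ge n+1$, so Theorem \ref{purity-pf} gives the
same vanishing. By \eqref{coniveau}, we get $H^i_Z(X,\bZ/p^r(n))=0$ for
$i\le n$, which is the first assertion.

For $R$ as in the second assertion, $R[\frac1p]$ and $\widehat R[\frac1p]$ have
the same \'etale cohomology with coefficients in $\mu_{p^r}^{\otimes n}$ by the
Fujiwara--Gabber theorem. Hence, by \S\ref{syn}(b), the rings $R$ and
$\widehat R$ have the same syntomic cohomology. By the Nesterenko--Suslin
isomorphism of L\"uders--Morrow \cite{LM23}, cup products of Kummer classes then
give $K_n^M(R)/p^r\cong H^n(R,\bZ/p^r(n))$. Thus the second assertion follows
from the first.
\end{proof}

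\subsection{Low degree cohomology in characteristic $p$}

\begin{lem}\label{regular}
For a regular local $\bF_p$-algebra $(R,\fm)$, we have $H^i_\fm(R,\bZ/p(w))=0$
for $i<w+\dim(R)$.
\end{lem}

\begin{proof}
We view the target of \eqref{cartier} as a $B$-module via Frobenius. For smooth
$B$, the Cartier isomorphism shows that both terms of \eqref{cartier} are
projective modules. Hence they are flat for $B=R$. Their formation commutes with
localization, so their local cohomology is concentrated in degree $\dim(R)$. The
claim now follows from \S\ref{charp}.
\end{proof}

\begin{prop}\label{low}
Let $R$ be a Noetherian local $\bF_p$-algebra that is a complete intersection
and is regular in codimension $s-1$, and let $F$ be its total ring of fractions.
\begin{enumerate}
\item We have $H^i(R,\bZ/p(w))=0$ for $i<\min(w,s)$.
\item If $1\le w<s$, then $F$ is a field and $H^w(R,\bZ/p(w))\to\nu^w(F)$ is
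injective.
\item If $1\le w<s-1$, then the image of this map is
$\bigcap_{\mathrm{ht}(\fp)=1}\nu^w(R_\fp)$.
\end{enumerate}
\end{prop}

\begin{proof}
We use \eqref{coniveau} with $Z=X=\Spec(R)$. By Theorem \ref{purity-pf}, the
singular points contribute only in total degrees $\ge s$. By
Lemma \ref{regular}, the regular points of height $a$ contribute only in total
degrees $\ge w+a$. This gives (a).

In (b), the ring $R$ is a normal domain by Serre's criterion, and only the
generic point contributes in total degree $w$. Thus
$H^w(R,\bZ/p(w))=E_\infty^{0,w}\subset\nu^w(F)$.

In (c), moreover, no point of height $\ge2$ contributes in total degree $w+1$,
so $E_\infty^{0,w}$ is the kernel of $d_1$. A class lies in this kernel if and
only if it extends to $R_\fp$ for every prime $\fp$ of height $1$.
\end{proof}

\section{Consequences for $K$-groups and Chow groups}\label{s:K}

We convert Proposition \ref{low} into Theorem \ref{K} by means of a spectral
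sequence that we review in \S\ref{s:ss}. We then show that the bounds are
optimal, and we conclude with cycles of codimension two.

\subsection{From syntomic cohomology to $K$-theory}\label{s:ss}

\begin{pp}[The regular case]\label{GL}
Let $P$ be an ind-smooth local $\bF_p$-algebra and let $w\ge0$. The group
$K_w(P)$ has no $p$-torsion, $K_w(P)/p$ is generated by symbols, and there is a
natural isomorphism
\[
K_w(P)/p\cong\nu^w(P),\qquad
\{u_1,\dots,u_w\}\mapsto\dlog u_1\wedge\dots\wedge\dlog u_w .
\]
If the residue field is infinite, then the same holds for $K_w^M(P)$. These
statements combine the results of \cite{BK86}, \cite{Izh91}, \cite{GL00}, and
\cite{Ker09} with a passage to filtered colimits; see \cite[\S5]{Mor19} and
\cite{KM21}.
\end{pp}

\begin{pp}[A resolution]\label{res}
For an $\bF_p$-algebra $B$, let $\bF_p[B]$ be the polynomial algebra on the set
$B$, and let $T(B)$ be its Henselization along the kernel of $\bF_p[B]\to B$. By
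the universal property of Henselization, $T$ is a comonad.

For a local $\bF_p$-algebra $R$, we obtain an augmented simplicial ring
$P_\bullet\to R$ with $P_i:=T^{i+1}(R)$. Each $P_i$ is ind-smooth, and each
$P_i\to R$ is surjective with a Henselian kernel. In particular, $P_i$ is local
with the same residue field as $R$. The maps $b\mapsto[b]$ give an extra
degeneracy on underlying sets. Hence the surjection $P_\bullet\to R$ is a weak
equivalence of simplicial abelian groups, so it is a trivial Kan fibration.
\end{pp}

The next statement is known: it is the spectral sequence obtained by left Kan
extension from smooth algebras, as in \cite{EM23}, combined with the rigidity of
$\widetilde\nu^w$ from \cite{CMM21}. We recall the proof because we need the
form of the edge maps.

\begin{prop}\label{ss}
For a local $\bF_p$-algebra $R$ and $P_\bullet$ as above, we have
\[
H^{w+1}(R,\bZ/p(w))\cong\widetilde\nu^w(R)\quad\text{and}\quad
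H^{w-a}(R,\bZ/p(w))\cong\pi_a(\nu^w(P_\bullet))\ \text{ for } a\ge0 .
\]
There is a first quadrant spectral sequence
\[
E^2_{a,w}=H^{w-a}(R,\bZ/p(w))\ \Rightarrow\ K_{a+w}(R;\bZ/p).
\]
Its edge map $e_w\colon H^w(R,\bZ/p(w))\to K_w(R;\bZ/p)$ is induced by
$\nu^w(P_0)\cong K_w(P_0)/p\to K_w(R)/p$.
\end{prop}

\begin{proof}
Let $J$ be the kernel of $P_i\to R$. The kernel of the surjection
$\Omega^w_{P_i}/d\Omega^{w-1}_{P_i}\to\Omega^w_R/d\Omega^{w-1}_R$ is generated
by the forms $a\,dy_1\wedge\dots\wedge dy_w$ with $a\in J$. By Hensel's lemma,
the equation
\begin{equation}\label{AS}
(y_1\cdots y_w)^{p-1}b^p-b=a
\end{equation}
has a solution $b\in J$, so these forms lie in the image of $C^{-1}-1$. Thus
$\widetilde\nu^w(P_\bullet)$ is the constant simplicial group
$\widetilde\nu^w(R)$. By \S\ref{charp}, we obtain a fiber sequence
\[
|\nu^w(P_\bullet)|[-w]\to\bZ/p(w)(R)\to\widetilde\nu^w(R)[-w-1],
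\]
which gives the first assertion.

The group $\GL_m(P_i)$ is the preimage of $\GL_m(R)$ in the ring of matrices
over $P_i$. Therefore $\GL_m(P_\bullet)\to\GL_m(R)$ is a trivial Kan fibration,
and
\[
\textstyle\big|\bigsqcup_mB\GL_m(P_\bullet)\big|\simeq\bigsqcup_mB\GL_m(R)
\]
as $\mathbb E_\infty$-monoids. Finite projective modules over local rings are
free, and group completion commutes with colimits, so
$|K(P_\bullet)|\simeq K(R)$. By \S\ref{GL}, we have
$K_w(P_i;\bZ/p)\cong\nu^w(P_i)$. The spectral sequence of the simplicial
spectrum $K(P_\bullet)/p$ is then the desired one.
\end{proof}

\subsection{The torsion theorem and its sharpness}

\begin{thm}\label{K-pf}
Theorem {\upshape\ref{K}} holds.
\end{thm}

\begin{proof}
Suppose that $R$ is regular in codimension $n-1$, and let $m\le n+1$. In total
degree $m$, the terms of the spectral sequence of Proposition \ref{ss} with
$a\ge1$ are
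\[
E^2_{a,\,m-a}=H^{m-2a}(R,\bZ/p(m-a)).
\]
Since $m-2a<\min(m-a,n)$, they vanish by Proposition \ref{low}(a). Thus $e_m$ is
surjective. Its image lies in $K_m(R)/p$, so
\begin{equation}\label{onto}
e_m\colon H^m(R,\bZ/p(m))\twoheadrightarrow K_m(R)/p=K_m(R;\bZ/p)
\quad\text{for } m\le n+1 .
\end{equation}
The case $m=n+1$ shows that $K_n(R)[p]=0$, which is (a).

For (b), we consider the composite
\[
H^n(R,\bZ/p(n))\xrightarrow{e_n}K_n(R)/p\to K_n(F)/p\cong\nu^n(F).
\]
It is the restriction map, as one checks on the group $\nu^n(P_0)$, which
surjects onto the source. By Proposition \ref{low}(b), it is injective. In view
of \eqref{onto}, the map $e_n$ is then bijective and (b) holds for $r=1$. For a
general $r$, suppose that $\alpha\in K_n(R)$ becomes divisible by $p^r$ in
$K_n(F)$. Then $\alpha=p\alpha'$ for some $\alpha'\in K_n(R)$. Since $K_n(F)$
has no $p$-torsion, $\alpha'$ becomes divisible by $p^{r-1}$, and we conclude by
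induction.

For $r=1$, part (c) follows from the bijectivity of $e_n$,
Proposition \ref{low}(c), and \S\ref{GL} applied to the regular rings $R_\fp$.
For $r>1$, let $\alpha\in K_n(F)$ come modulo $p^r$ from every $K_n(R_\fp)$. By
the case $r=1$, after subtracting an element of $K_n(R)$ we may assume that
$\alpha=p\gamma$. We choose $\alpha_\fp\in K_n(R_\fp)$ that maps to $\alpha$
modulo $p^r$. By (b) for $R_\fp$, we have $\alpha_\fp=p\gamma_\fp$. Since
$K_n(F)$ has no $p$-torsion, $\gamma_\fp$ maps to $\gamma$ modulo $p^{r-1}$. By
induction, $\gamma$ comes from $K_n(R)$ modulo $p^{r-1}$, so $\alpha$ does
modulo $p^r$.

Finally, suppose that the residue field is infinite. We have
$\pi_0(P_\bullet^\times)=R^\times$, and every Steinberg relation in $R$ lifts to
$P_0$, so $\pi_0(K_n^M(P_\bullet))=K_n^M(R)$. By \S\ref{GL}, multiplication by
$p$ on $K_n^M(P_\bullet)$ is injective with cokernel $\nu^n(P_\bullet)$.
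Proposition \ref{ss} therefore gives an exact sequence
\[
H^{n-1}(R,\bZ/p(n))\to K_n^M(R)\xrightarrow{p}K_n^M(R)\to H^n(R,\bZ/p(n))\to0 .
\]
Under the assumption of (a), the first term vanishes by
Proposition \ref{low}(a). Under the assumption of (b), the bijectivity of $e_n$
gives $K_n^M(R)/p\cong K_n(R)/p$. Neither $K_n^M(R)$ nor $K_n(R)$ has
$p$-torsion, so the same holds modulo $p^r$.
\end{proof}

To show that the bounds are optimal, we use the following nonvanishing of
symbols. Symbols of this type were used by Geisser--Hesselholt \cite{GH12} to
detect singularities.

\begin{lem}\label{symbol}
Let $k$ be a field of characteristic $p$, and let $(R,\fm)$ be a Noetherian
local $k$-algebra with residue field $k$. If $y_1,\dots,y_n\in\fm$ are linearly
independent in $\fm/\fm^2$, then
\[
\{1+y_1,\dots,1+y_n\}\notin pK_n(R).
\]
\end{lem}

\begin{proof}
The Dennis trace gives a map of graded rings
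\[
K_*(R)\to\mathrm{HH}_*(R/k)\to\mathrm{HH}_*(R/k,k)\cong\Tor^R_*(k,k)
\]
whose target is killed by $p$. Up to a sign, it sends $1+y_i$ to the class of
$y_i$ in $\Tor_1^R(k,k)\cong\fm/\fm^2$. The product map
$\bigwedge^n(\fm/\fm^2)\to\Tor_n^R(k,k)$ is injective by
\cite[Chapter~IV, Appendix~I]{Ser00}, so the symbol has a nonzero image.
\end{proof}

\begin{eg}\label{sharp}
Let $k$ be a perfect field of characteristic $p$, let $d\ge0$, and set
\[
P:=k[x_1,\dots,x_d]_{(x_1,\dots,x_d)}\quad\text{and}\quad
R:=P[z]/(z^p-x_1^{p+1}-\dots-x_d^{p+1}).
\]
The ring $R$ is a local hypersurface of dimension $d$ and embedding dimension
$d+1$. By the Jacobian criterion, it is regular in codimension $d-1$.

Let $\sigma:=\{1+x_1,\dots,1+x_d,1+z\}\in K_{d+1}(R)$. The Frobenius of $R$
multiplies $\sigma$ by $p^{d+1}$ and factors through $P$. The group $K_{d+1}(P)$
is $p$-divisible by \S\ref{GL}, because $\Omega^{d+1}_P=0$. Hence
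$p^{d+1}\sigma=p^{d+2}\tau$ for some $\tau\in K_{d+1}(R)$. The element
$\sigma-p\tau$ is killed by $p^{d+1}$ and is nonzero by Lemma \ref{symbol}. Thus
$K_{d+1}(R)$ has $p$-torsion, and the bound in Theorem \ref{K}(a) is optimal.

If $d\ge1$, then $R$ is a domain, and the relation $\sum_ix_i^p\,dx_i=0$ gives
$dx_1\wedge\dots\wedge dx_d=0$ in $\Omega_F^d$. By \S\ref{GL}, the symbol
$\{1+x_1,\dots,1+x_d\}$ then vanishes in $K_d(F)/p$. It does not vanish in
$K_d(R)/p$ by Lemma \ref{symbol}, so the bound in Theorem \ref{K}(b) is optimal
as well.
\end{eg}

\begin{eg}\label{CM}
Let $d\ge3$, and let $R$ be the local ring at the vertex of the $p$-th Veronese
subring of $k[x_1,\dots,x_d]$. It is Cohen--Macaulay and regular in codimension
$d-1$. The elements $u:=x_1^p$ and $v:=x_2^p$ are linearly independent in
$\fm/\fm^2$, but $u/v$ is a $p$-th power in $F$, so $du\wedge dv=0$ in
$\Omega^2_F$. As above, $\{1+u,1+v\}$ is a nonzero element of the kernel of
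$K_2(R)/p\to K_2(F)/p$. Thus, in Theorem \ref{K}(b), no bound on the codimension
of the singular locus can replace the complete intersection assumption.
\end{eg}

\subsection{Cycles of codimension two}

The last step uses Bloch's method of controlling torsion cycles by cohomology in
degree three.

\begin{thm}\label{CH-pf}
Theorem {\upshape\ref{CH}} holds.
\end{thm}

\begin{proof}
The regular locus $U\subset\Spec(R)$ is open and its complement has codimension
$\ge5$, so $\CH^2(\Spec R)\cong\CH^2(U)$. By the Gersten conjecture in equal
characteristic \cite{Pan03}, we have
$\CH^2(U)\cong H^2_{\mathrm{Zar}}(U,\mathcal K_2)$. By \S\ref{GL},
multiplication by $p$ on the Zariski sheaf $\mathcal K_2$ of $U$ is injective
with cokernel $\nu^2$. Moreover, by \S\ref{charp}, the lowest Zariski cohomology
sheaf of $\bZ/p(2)$ on $U$ is $\nu^2$, placed in degree $2$. We obtain
\[
\CH^2(U)[p]\twoheadleftarrow H^1_{\mathrm{Zar}}(U,\nu^2)
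\hookrightarrow H^3(U,\bZ/p(2)).
\]
By Theorem \ref{global} and Proposition \ref{ss}, the last group is
$H^3(R,\bZ/p(2))\cong\widetilde\nu^2(R)$. This group vanishes: for all
$a,y_1,y_2\in R$, the equation \eqref{AS} defines an \'etale $R$-scheme with a
nonempty closed fiber, so it has a solution in the strictly Henselian ring $R$.
\end{proof}

\end{document}
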